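# Jet parametrization of CR mappings at points of infinite type

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Let $M\subset\mathbb C^N$ and $M'\subset\mathbb C^{N'}$ be smooth generic submanifolds passing through $p_0$ and $p_0'$. Baouendi, Ebenfelt and Rothschild [BER1, Theorem 1] proved that CR submersive mappings $(M,p_0)\to(M',p_0')$ depend rationally on a jet of fixed order, and that the parametrization converges in the real-analytic case. They assumed that $M$ is of finite type at $p_0$ and that $M'$ is finitely nondegenerate at $p_0'$.

In this paper we remove both conditions at the base point for submersions between submanifolds of equal codimension, and in particular for equivalences. We assume only that $M'$ is holomorphically nondegenerate and *generically of finite type* (see §1). A connected real-analytic $M'$ has these properties at every point as soon as it is finitely nondegenerate and of finite type at one point.

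Write $\hat{\mathcal F}$ for the set of formal holomorphic mappings $(M,p_0)\to(M',p_0')$ whose differential at $p_0$ has rank $N'$. In the real-analytic case, $\mathcal F$ denotes the set of convergent ones, with its usual inductive limit topology. Let $J^k$ be the space of $k$-jets of mappings $(\mathbb C^N,p_0)\to(\mathbb C^{N'},p_0')$, and $J^k_*$ the open set of jets of rank $N'$.

**Theorem 1.** *Let $M$ and $M'$ be smooth generic submanifolds of the same codimension, with $M'$ holomorphically nondegenerate and generically of finite type at $p_0'$. There are an integer $k$, depending only on $(M',p_0')$, and a formal series*
$$\Psi(Z,\Lambda)=\sum_\alpha\frac{P_\alpha(\Lambda)}{P(\Lambda)^{l_\alpha}}(Z-p_0)^\alpha,\tag{0.1}$$
*where $P$ and $P_\alpha$ are scalar and $\mathbb C^{N'}$-valued polynomials on $J^k$ and $l_\alpha\ge0$, such that:*

(i) *Every $H\in\hat{\mathcal F}$ satisfies $P(j^k_{p_0}H)\neq0$ and $H=\Psi(\cdot,j^k_{p_0}H)$.*

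*If $M$ and $M'$ are real-analytic, then also:*

(ii) *The map $j^k_{p_0}$ is a homeomorphism of $\mathcal F$ onto a closed, totally real, real-analytic submanifold $E$ of $J^k_*$ (possibly empty).*

(iii) *For each $\Lambda_0\in E$ there is a mapping $\Phi$, holomorphic near $(p_0,\Lambda_0)$ in $\mathbb C^N\times J^k$, with $\Psi(\cdot,\Lambda)=\Phi(\cdot,\Lambda)$ for all $\Lambda\in E$ near $\Lambda_0$. Thus (0.1) converges uniformly near $(p_0,\Lambda_0)$ in $\mathbb C^N\times E$.*

The order $k$ is locally bounded. Denote by $\operatorname{Aut}(M,p)$ the stability group of $M$ at $p$, and by $G^k_p$ the group of invertible $k$-jets fixing $p$.

**Theorem 2.** *Let $M$ be a connected, real-analytic, holomorphically nondegenerate generic submanifold which is of finite type at some point. For each compact $C\subset M$, a single $k$ serves in Theorem 1 for all targets $(M,p)$ with $p\in C$. In particular, for every $p\in C$,*
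$$j^k_p:\operatorname{Aut}(M,p)\to G^k_p$$
*is an isomorphism of topological groups onto a closed, totally real Lie subgroup.*

For hypersurfaces this gives a characterization with no assumption on the point.

**Corollary 3.** *Let $M\subset\mathbb C^N$, $N\ge2$, be a connected real-analytic hypersurface and $p\in M$. Some $j^k_p$ maps $\operatorname{Aut}(M,p)$ homeomorphically onto a closed Lie subgroup of $G^k_p$ if and only if $M$ is holomorphically nondegenerate.*

An application to global automorphisms is given in §6.

Three features of [BER1] necessarily fail in this generality. The mappings cannot be merely CR submersive (Example 2.2.1). The series (0.1) may diverge off $E$, and $E$ need not be algebraic (Example 2.2.2). Finally, $k$ has no bound in terms of the dimension, even in $\mathbb C^2$ [Z2]. Submanifolds of different codimensions, which [BER1] allows, are not treated here.

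We now describe earlier work; [LM3] is a survey. At points of finite type, the results of Chern–Moser [CM], Zaitsev [Z1] and [BER1] were extended by Ebenfelt–Lamel–Zaitsev [ELZ] and Lamel–Mir [LM1]. Juhlin and Lamel [JL1] obtained a jet parametrization and a Lie group structure for all holomorphically nondegenerate real-analytic submanifolds of finite type *at the base point*. See [DJL] for families.

At points of infinite type, unique determination by a finite jet was conjectured in [BMR]. For results on this conjecture see [ELZ], [LM2] and especially Juhlin [Ju]. We claim no novelty for the uniqueness statement contained in (i). Kowalski [Ko] proved (i) for hypersurfaces of 1-infinite type in $\mathbb C^2$. Juhlin and Lamel [JL2] studied formal mappings between nonminimal hypersurfaces, and showed that the stability group is a Lie group in the 1-infinite type case.

The principal new statements are (ii), (iii) and Theorem 2 at arbitrary points of infinite type. To our knowledge, (ii) and (iii) were not known in this generality even in $\mathbb C^2$. They cannot be proved by showing that formal equivalences converge, since Kossovskiy and Shafikov [KS] found divergent ones. We prove instead that the automorphisms which do converge have a common domain of convergence when their jets are near the identity.

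The proof uses the iterated reflection and the singular implicit function argument of [BER1]. Singular complete systems were introduced into the subject in [E] and [ELZ], and blow-ups were used in [LM2]. The main additional tool is an a priori estimate for holomorphic solutions of an ordinary differential system at a possibly irregular singular point (§3.4).

## §1. Preliminaries on formal submanifolds and mappings

We place the base points at the origin. A *formal generic submanifold* $M\subset\mathbb C^N$ of codimension $d$ is an ideal $I\subset\mathbb C[[Z,\zeta]]$, invariant under $f(Z,\zeta)\mapsto\bar f(\zeta,Z)$, which is generated by $d$ series without constant term having independent $Z$-differentials at $0$. A smooth generic submanifold defines such an ideal by Taylor expansion. A formal mapping $H$ sends $M$ into $M'$ if $(H(Z),\bar H(\zeta))$ pulls $I'$ back into $I$. The group of formal automorphisms is denoted by $\widehat{\operatorname{Aut}}(M,0)$.

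Put $n=N-d$. After reordering the coordinates, write $Z=(z,w)$ and $\zeta=(\chi,\tau)$ in $\mathbb C^n\times\mathbb C^d$, so that $I$ is generated by either of
$$\rho=\tau-\bar Q(\chi,Z),\qquad \rho^*=w-Q(z,\zeta).$$
The complexification $\mathcal M=\{\rho=0\}$ has coordinates $x=(Z,\chi)\in\mathbb C^m$, where $m=N+n$. We shall allow linear changes of $x$. Let $\mathbb K$ be the fraction field of $\mathbb C[[x]]$. For real-analytic $M$ we may use the fraction field of $\mathbb C\{x\}$ instead.

The vector fields
$$L_j=\partial_{\chi_j}+\bar Q_{\chi_j}\cdot\partial_\tau,\qquad \tilde L_j=\partial_{z_j}+Q_{z_j}\cdot\partial_w,\qquad 1\le j\le n,\tag{1.1}$$
are tangent to $\mathcal M$, and $L_jZ=\tilde L_j\zeta=0$.

We call $M$ *generically of finite type* at $0$ if the Lie algebra generated by (1.1) has rank $m$ over $\mathbb K$. We call $M$ *holomorphically nondegenerate* at $0$ if no nonzero formal vector field $a(Z)\cdot\partial_Z$ preserves $I$. For connected real-analytic $M$, the first condition holds at every point if $M$ is of finite type somewhere. The second agrees with the usual analytic notion and is independent of the point [BER1, §2.2], [BER2, Chapter XI].

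**Lemma 1.2.** *If $M$ is holomorphically nondegenerate, there is $\ell$ such that each of the families*
$$\{L^\alpha\rho_{j,Z}\},\qquad\{\tilde L^\alpha\rho_{j,\zeta}\},\qquad |\alpha|\le\ell,\quad 1\le j\le d,$$
*restricted to $\mathcal M$, has rank $N$ over $\mathbb K$.*

*Proof.* We have $L^\alpha\rho_Z=-\partial_\chi^\alpha\bar Q_Z$. Suppose the rows of all these matrices, evaluated at $\chi=0$, had rank less than $N$ over the fraction field of $\mathbb C[[Z]]$. Then some $a(Z)\ne0$ would satisfy $\bar Q_Z(\chi,Z)a(Z)=0$, contrary to hypothesis.

Conjugation gives the second assertion for $\rho^*$. By the Leibniz rule, the spans do not depend on the choice of generators of $I$. ∎

The next lemma reduces Theorem 1 to automorphisms.

**Lemma 1.3.** *Let $M$ and $M'$ have the same codimension, with $M'$ holomorphically nondegenerate. Let $H^0\in\hat{\mathcal F}$ and let $\iota$ be a formal right inverse of $H^0$. Then $F\mapsto F\circ H^0$ is a bijection $\widehat{\operatorname{Aut}}(M',0)\to\hat{\mathcal F}$, with inverse $H\mapsto H\circ\iota$.*

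*Proof.* Given $H\in\hat{\mathcal F}$, choose coordinates $Z=(Z',Z'')$ in which $H=Z'$. The components of $\rho'(Z',\zeta')$ are $d$ elements of $I$ with independent differentials, so they generate $I$. Expanding in $Z''$, we see that $a'(Z)\cdot\partial_{Z'}+a''(Z)\cdot\partial_{Z''}$ preserves $I$ exactly when $a'=0$, that is, when it annihilates $H$.

Hence all members of $\hat{\mathcal F}$ are annihilated by the same vector fields. In coordinates adapted to $H^0$, each of them is therefore a function $F(Z')$, and $F$ is an automorphism of $M'$. ∎

## §2. Parametrization of automorphisms

### §2.1. Main results

Throughout this subsection and §§3–5, $M$ is holomorphically nondegenerate and generically of finite type at $0$. We drop the base point from $j^k$ and $G^k$, and write $\Lambda_1$ for the linear part of a jet $\Lambda$.

Consider the following linear system on $\mathcal M$, with $\mathbb C^N$-valued unknowns:
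$$L_jh=0,\qquad\tilde L_jg=0,\qquad\rho_Zh+\rho_\zeta g=0.\tag{2.1.1}$$
Its formal solutions correspond to the vector fields $h(Z)\cdot\partial_Z+g(\zeta)\cdot\partial_\zeta$ preserving $I$. Call $k\ge1$ *admissible* if the only formal solution with $h=O(|Z|^{k+1})$ is $h=g=0$.

**Theorem 2.1.2.** *Admissible integers exist. If $k$ is admissible, each Taylor coefficient of $H\in\widehat{\operatorname{Aut}}(M,0)$ is a fixed polynomial in $\Lambda=j^kH$ and $1/\det\Lambda_1$. Moreover, $j^k\widehat{\operatorname{Aut}}(M,0)$ is a real algebraic subgroup of $G^k$.*

**Theorem 2.1.3.** *If $M$ is real-analytic and $k$ is admissible, then* (ii) *and* (iii) *of Theorem 1 hold for $(M',0)=(M,0)$.*

Theorem 2.1.3 rests on the following extension theorem, in which the mappings need not fix the origin.

**Theorem 2.1.4.** *Let $M$ be real-analytic. There are an integer $K$, a neighborhood $W$ of the identity in the space of polynomial mappings of degree less than $K$, a ball $\Omega$ about $0$, and a constant $C$, with the following property. If a holomorphic germ $H$ at $0$ sends $M$ into $M$ and its Taylor polynomial of degree $K-1$ lies in $W$, then $H$ extends holomorphically to $\Omega$, and $|H|\le C$ there.*

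### §2.2. Limits of the results

**Example 2.2.1.** Let $M\subset\mathbb C^3$ be given by
$$\operatorname{Im}w_1=|z|^2,\qquad\operatorname{Im}\big(w_2e^{-i|z|^4}\big)=0.$$
It is 1-nondegenerate at $0$, and of finite type where $w_2\neq0$. For every integer $j\ge2$ and every $c\in\mathbb R$, the mapping $(j^{1/4}z,\ j^{1/2}w_1,\ cw_2^j)$ sends $M$ into itself and is CR submersive at $0$. Its $(j-1)$-jet does not depend on $c$. So the CR submersive self-mappings of $M$ are not determined by jets of any fixed order.

**Example 2.2.2.** For $(z_1,z_2,s)\in\mathbb C^2\times\mathbb R$ near $0$, let $b$ be the real-analytic solution, vanishing at $0$, of
$$b=|z_2|^2\Big(\operatorname{Im}(z_1e^{-ib})+\operatorname{Re}\int_0^b\frac{s\,e^{-iy}}{1-isy}\,dy\Big).$$
Let $M\subset\mathbb C^3$ be the hypersurface parametrized by $w=s/(1-isb)$.

Near points of $M$ with $s\ne0$, use the coordinates
$$T=-1/w,\qquad U=z_1e^{-T}-\int^Te^{-y}\frac{dy}y,\qquad V=z_2e^{T/2},$$
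with a primitive that is real on the real axis. There $T=-1/s+ib$ on $M$, and $M$ becomes $\operatorname{Im}T=|V|^2\operatorname{Im}U$. This is Levi nondegenerate where $V\neq0$, so our theorems apply at $0$.

The field $\partial_T$ is
$$X=(z_1-w)\partial_{z_1}-\tfrac12z_2\partial_{z_2}+w^2\partial_w.$$
Its time-one map therefore lies in $\operatorname{Aut}(M,0)$. Euler's divergent series $f(w)=\sum_{j\ge1}(j-1)!\,w^j$ satisfies $w^2f'=f-w$. In the formal coordinates $(\tilde z_1,z_2,w)$, where $\tilde z_1=z_1-f(w)$, the time-one map is $(e\tilde z_1,\ e^{-1/2}z_2,\ w/(1-w))$. The semisimple parts of its jets are thus the jets of
$$S(z_1,z_2,w)=\big(ez_1-(e-1)f(w),\ e^{-1/2}z_2,\ w\big).$$

A real algebraic linear group contains the semisimple parts of its elements. Theorem 2.1.2, applied to all admissible $k$, shows that the divergent mapping $S$ is a formal automorphism. By uniqueness, $j^kS\notin j^k\operatorname{Aut}(M,0)$. Hence $j^k\operatorname{Aut}(M,0)$ is not algebraic for any admissible $k$.

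## §3. Tools for the proofs

### §3.1. A spanning lemma

The following is an operator form, at the generic point, of the Segre mapping criterion [BER1, Theorem 3.1.9].

**Lemma 3.1.1.** *There are $Y_1,\dots,Y_m$ among the fields (1.1), repetitions allowed, such that the operators $Y^a=Y_1^{a_1}\cdots Y_m^{a_m}$, $a\in\mathbb Z_+^m$, span over $\mathbb K$ all linear differential operators in $x$ with coefficients in $\mathbb K$.*

*Proof.* Given $Y_1,\dots,Y_j$, the ring homomorphism
$$\gamma_j^*=e^{t_1Y_1}\cdots e^{t_jY_j}:\mathbb C[[x]]\to\mathbb C[[x,t]]$$
is composition with a series $\gamma_j=x+O(t)$. It is injective. We choose the fields inductively so that $\partial\gamma_j/\partial t$ has generic rank $j$.

Suppose this is done for some $j<m$. Appending a field $Y$ adds, at $t_{j+1}=0$, the column $\gamma_j^*(Yx)$. If no choice raises the rank, the chain rule gives $\gamma_j^*Y=Y'\gamma_j^*$ for each $Y$ in (1.1). Here $Y'$ is a combination of $\partial_{t_1},\dots,\partial_{t_j}$ over the fraction field of $\mathbb C[[x,t]]$. This property passes to commutators. The Lie algebra then has rank at most $j$, a contradiction.

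Put $\gamma=\gamma_m$. Taylor's formula gives
$$\sum_a\frac{t^a}{a!}Y^a=\sum_\alpha\frac{(\gamma-x)^\alpha}{\alpha!}\partial^\alpha.$$
If a $\mathbb K$-linear form $\mu$ annihilates all $Y^a$, then $F(y)=\sum\mu(\partial^\alpha)y^\alpha/\alpha!$ satisfies $F(\gamma-x)=0$ in $\mathbb K[[t]]$. Since $\det\partial\gamma/\partial t\ne0$, the same holds for the first derivatives of $F$, and inductively for all its derivatives. Setting $t=0$ gives $\mu=0$. ∎

From now on $r=2m\ell$, with $\ell$ as in Lemma 1.2.

### §3.2. The linear complete system

**Proposition 3.2.1.** *There are a list $u=(u_1,\dots,u_\nu)$ of derivatives of order at most $r$ of components of $h$, and matrices $A_j,B,B'$ over $\mathbb K$, such that*
$$\partial_{x_j}u=A_ju,\qquad h=Bu,\qquad g=B'u\tag{3.2.2}$$
*are linear differential consequences of (2.1.1) over $\mathbb K$. The operators $\partial_{x_j}-A_j$ commute.*

*Proof.* Let $\mathcal V$ be the left $\mathbb K[\partial]$-module with generators $h_i,g_i$ and relations (2.1.1). Let $\mathcal A_j$ and $\mathcal B_j$ be the $\mathbb K$-spans of the derivatives of order at most $j$ of $h$ and of $g$, respectively.

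Since $L_i\partial^\beta h=[L_i,\partial^\beta]h$, we have $L_i\mathcal A_j\subset\mathcal A_j$. Likewise $\tilde L_i\mathcal B_j\subset\mathcal B_j$. Applying $L^\alpha$ to the last relation in (2.1.1) and using Lemma 1.2 gives $\mathcal A_0\subset\mathcal B_\ell$. Thus $\mathcal A_j\subset\mathcal B_{j+\ell}$, and symmetrically $\mathcal B_j\subset\mathcal A_{j+\ell}$.

It follows that any power of one of the fields (1.1) maps $\mathcal A_j$ into $\mathcal A_{j+2\ell}$. So $Y^ah_i\in\mathcal A_r$ for all $a$, and Lemma 3.1.1 gives $\mathcal V=\mathcal A_r$.

Choose a basis $u$ of $\mathcal V$ among the derivatives spanning $\mathcal A_r$. This gives (3.2.2). The commutation follows from $\partial_{x_i}\partial_{x_j}u=\partial_{x_j}\partial_{x_i}u$ and the independence of the entries of $u$. ∎

### §3.3. A nonlinear complete system

Here $M$ is real-analytic. A *perturbation of order $K$* is a $\mathbb C^d$-valued holomorphic germ $\sigma(Z,\zeta,\lambda)$ at $0$, all of whose terms have degree at least $K$ in $(Z,\zeta)$. The parameter $\lambda$ has any finite dimension. A *$\sigma$-solution* with parameter $\lambda$ is a pair of holomorphic germs $h(Z)=O(|Z|^K)$, $g(\zeta)=O(|\zeta|^K)$ such that
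$$\rho(Z+h,\zeta+g)+\sigma(Z+h,\zeta+g,\lambda)=0\quad\text{on }\mathcal M.\tag{3.3.1}$$
Write $D^jh=(\partial_x^\beta h)_{|\beta|\le j}$.

**Proposition 3.3.2.** *After a linear change of $x$, there are an integer $c\ge1$ and holomorphic germs $\phi_j(t,s,\eta)$, with $\phi_j(t,s,0)=0$, having the following property. For every sufficiently large $K$ and every perturbation $\sigma$ of order $K$, there are holomorphic germs $\psi_j$ such that, for all $\sigma$-solutions with $\lambda$ in a fixed neighborhood of $0$, the list $u=D^rh$ satisfies*
$$\partial_{x_j}u=\phi_j(t,s,u/t^c)+t^{K-c}\psi_j(t,s,\lambda,u/t^c),\qquad1\le j\le m,\tag{3.3.3}$$
*at $x=(t,ts)$, for $(t,s)\in\mathbb C\times\mathbb C^{m-1}$ near $0$.*

It is essential that $c$ and the $\phi_j$ do not depend on $K$ or $\sigma$.

*Proof.* Choose a nonzero $N\times N$ minor from each family in Lemma 1.2. Express each $\partial^\alpha$, $|\alpha|\le r+1$, by Lemma 3.1.1. Let $\delta$ be the product of the two minors and of the finitely many denominators that occur. Choose the $x_1$-axis so that the lowest homogeneous part of $\delta$ does not vanish on it. After the substitution $x=(t,ts)$, every factor of $\delta$ is a power of $t$ times a unit.

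For finite lists $f,y$ of linear differential expressions in $h,g$, write $f\prec y$ if there is an identity
$$f=\phi(t,s,y/t^c)+t^{K-c}\psi(t,s,\lambda,y/t^c),\qquad\phi(t,s,0)=0,\tag{3.3.4}$$
with the same quantifiers as in the proposition. For large $K$, the list $y/t^c$ is holomorphic and vanishes at $t=0$, so the substitution makes sense. Clearly $y\prec y$. We use three further rules.

(a) *The relation $f\prec y$ is preserved under linear combinations of left sides with coefficients in $\mathbb C\{t,s\}[1/t]$.* Indeed, $t^{-1}\phi(t,s,t\eta)$ is holomorphic. So both $f/t$ and $f$ have the form (3.3.4) with exponent $c+1$.

(b) *If $f\prec y$ and $y\prec y'$, then $f\prec y'$.* By (a), $y/t^c=\phi'+t^{K-c'}\psi'$, where $c'\ge c$ and $\phi',\psi'$ are evaluated at $y'/t^{c'}$. Substitute this in (3.3.4). For $K>c'$, the result differs from $\phi(t,s,\phi')$ by a holomorphic multiple of $t^{K-c'}$.

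(c) *If $f\prec y$ and $Y$ is a holomorphic vector field in $x$, then $Yf\prec(y,Yy)$.* The field $tY$ is holomorphic in $(t,s)$ and preserves the ideal $(t)$. Also
$$tY(y/t^c)=t\,(Yy/t^c)-c\,(Yt)(y/t^c).$$
Apply $tY$ to (3.3.4) and use (a).

We next show that $h\prec D^\ell g$. Put $y=D^\ell g$. Apply the operators $L^\alpha$ to (3.3.1), and keep the $N$ equations belonging to the chosen minor. Since $L_jh=0$, they have the form
$$R(x,h,y)+R^1(x,h,y,\lambda)=0.$$
Here $R$ is independent of $\sigma$, $R(x,0,0)=0$, and $R^1$ vanishes to order at least $K-\ell$ in $(x,h,y)$. The determinant of $J=R_h(x,0,0)$ is the chosen minor. So $J^{-1}=t^{-e}J'$ for some $e\ge0$ and some holomorphic $J'(t,s)$.

Set $h=t^{e+1}\xi$ and $y=t^{2e+2}\eta$. Then
$$R=t^{e+1}J\xi+t^{2e+2}S,\qquad R^1=t^{K-\ell}S^1,$$
with $S,S^1$ holomorphic and $S=0$ when $\xi=\eta=0$. The equations become
$$\xi+tJ'S+t^{K-\ell-2e-1}J'S^1=0.$$
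For large $K$, the implicit function theorem determines $\xi$ as a holomorphic function of $(t,s,\lambda,\eta)$. Modulo $t^{K-\ell-2e-1}$, this function agrees with the solution for $S^1=0$, which vanishes at $\eta=0$. This proves $h\prec D^\ell g$, with exponent $2e+2+\ell$. In the same way $g\prec D^\ell h$.

By (a)–(c), we have $D^jh\prec D^{j+\ell}g$ and $D^jg\prec D^{j+\ell}h$. Also $L_iD^jh\prec D^jh$ and $\tilde L_iD^jg\prec D^jg$. Hence $f\prec D^jh$ implies $Y_i^{a_i}f\prec D^{j+2\ell}h$ for every $a_i$. Therefore $Y^ah\prec D^rh$ for every $a$. By the choice of $\delta$ and (a), $D^{r+1}h\prec D^rh$, which is (3.3.3). ∎

### §3.4. An estimate at a singular point of a linear system

Let $\theta=t\,d/dt$. Let $\|v\|_\varepsilon$ be the maximum of the moduli of the components of $v$ on the circle $|t|=\varepsilon$.

**Lemma 3.4.1.** *Let $p\in\mathbb C[1/t]$. There are $b$ and $\varepsilon_0>0$ such that*
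$$\|v\|_\varepsilon\le\|\theta v-pv\|_\varepsilon$$
*for $0<\varepsilon\le\varepsilon_0$ and every scalar function $v$ holomorphic near $\{|t|\le\varepsilon\}$ with $\operatorname{ord}_0v\ge b$.*

*Proof.* Suppose that $\|v\|_\varepsilon=|v(t_0)|=1$, where $|t_0|=\varepsilon$, and that $\|\theta v-pv\|_\varepsilon<1$. The number $\beta=\theta v(t_0)/v(t_0)$ is real, because $|v|$ is maximal on the circle at $t_0$. It is at least $\operatorname{ord}_0v$, by the Schwarz lemma. (This observation is Jack's lemma [Ja].) We have $|p(t_0)-\beta|<1$. If $p$ is constant, this is impossible for $b\ge|p|+1$.

Suppose $p$ has a pole of order $\kappa\ge1$. Write
$$p(t_0e^{i\varphi})=|p|e^{-i\omega(\varphi)},\qquad\mu(\varphi)=|v(t_0e^{i\varphi})|.$$
Then $\omega'=-\operatorname{Re}(\theta p/p)$. Choose $\varepsilon_0$, depending only on $p$, so that $|p|\ge64$ and $\kappa/2\le\omega'\le2\kappa$ on the circle. Since $\beta\ge0$, we can take $|\omega(0)|\le1/2$. Wherever $\mu\ne0$,
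$$\big|\mu'-\mu|p|\sin\omega\big|\le1.$$
These conditions are unchanged on replacing $\mu(\varphi),\omega(\varphi)$ by $\mu(-\varphi),-\omega(-\varphi)$. So we may assume $\omega(0)\ge0$.

On $0\le\varphi\le1/(2\kappa)$ we have $\kappa\varphi/2\le\omega\le3/2$, hence $\sin\omega\ge\kappa\varphi/4$. First, $\mu'\ge-1$ gives $\mu\ge1/2$ on this interval. Then $\mu'\ge8\kappa\varphi-1$, and so
$$\mu\big(1/(2\kappa)\big)\ge1+\frac1\kappa-\frac1{2\kappa}>1.$$
This contradicts $\|v\|_\varepsilon=1$. ∎

**Proposition 3.4.2.** *Let $A(t)$ be a square matrix of meromorphic germs at $0$. There are an integer $b\ge0$ and $\varepsilon_0>0$ such that*
$$\|v\|_\varepsilon\le\varepsilon^{-b}\|\theta v-Av\|_\varepsilon$$
*for $0<\varepsilon\le\varepsilon_0$ and every vector function $v$ holomorphic near $\{|t|\le\varepsilon\}$ with $\operatorname{ord}_0v\ge b$.*

*Proof.* It suffices to prove the assertion after a substitution $t\mapsto t^q$, or after a change of unknown $v\mapsto T^{-1}v$ with $T$ an invertible meromorphic matrix. Indeed, the first rescales radii and orders of vanishing. The second changes norms by at most a fixed power of $\varepsilon$ and orders by a bounded amount. It replaces $A$ by
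$$A^T=T^{-1}AT-T^{-1}\theta T.$$

By the Hukuhara–Turrittin theorem [PS, Theorem 3.1], after a substitution $t\mapsto t^q$ there is an invertible $T$ over $\mathbb C((t))$ for which $A^T$ is upper triangular. Multiplying $T$ on the right by $\operatorname{diag}(t^e,t^{2e},\dots)$, with $e$ large, makes the entries above the diagonal $O(t)$. Truncating $T$ at a sufficiently high order changes $A^T$ only by $O(t)$.

We may therefore assume $A=\operatorname{diag}(p_j)+O(t)$ with $p_j\in\mathbb C[1/t]$. Lemma 3.4.1 gives
$$\|v\|_\varepsilon\le\|\theta v-Av\|_\varepsilon+C\varepsilon\|v\|_\varepsilon,$$
and the last term can be absorbed for small $\varepsilon$. ∎

## §4. Proofs of the main results

### §4.1. Proof of Theorem 2.1.2

Solutions of $\partial_{x_j}u=A_ju$ that are dependent over the fraction field of $\mathbb C[[x]]$ are dependent over $\mathbb C$. To see this, differentiate a shortest relation having one coefficient equal to $1$. By Proposition 3.2.1, the formal solutions of (2.1.1) thus form a finite-dimensional space, and $h=0$ implies $g=0$. The subspaces defined by $h=O(|Z|^{k+1})$ decrease and have zero intersection. So all large $k$ are admissible.

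We use the following standard facts on complex linear algebraic groups [OV, Chapter 3]. The image of a homomorphism is closed. A surjective homomorphism is surjective on Lie algebras. A bijective homomorphism is an isomorphism of varieties.

Let $\mathfrak m$ be the maximal ideal of $\mathbb C[[Z,\zeta]]$, and let $\mathcal S_l\subset G^l\times G^l$ be the stabilizer of $I+\mathfrak m^{l+1}$. The images of $\mathcal S_{l'}$ in $\mathcal S_l$, for $l'\ge l$, form a decreasing sequence of algebraic groups. It stabilizes at a group $\mathcal G_l$.

The maps $\mathcal G_{l+1}\to\mathcal G_l$ are surjective, and $\bigcap_l(I+\mathfrak m^l)=I$. Consequently $\mathcal G_l$ consists of the $l$-jets of the invertible pairs $(H(Z),\tilde H(\zeta))$ preserving $I$. Likewise, each element of its Lie algebra is the $l$-jet of a solution of (2.1.1).

Let $\Gamma_l\subset G^l$ be the first projection of $\mathcal G_l$. Let $k$ be admissible and $l\ge k$. The surjection $\Gamma_l\to\Gamma_k$ is injective on Lie algebras, so its kernel is finite. Jets tangent to the identity form a torsion-free group, so the kernel is trivial.

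The inverse map $\Gamma_k\to\Gamma_l$ is therefore regular. Its components extend to regular functions on $G^k$, that is, to polynomials in $\Lambda$ and $1/\det\Lambda_1$. This gives the required formula for the first member $H$ of every invertible pair preserving $I$, and in particular for automorphisms.

Finally, suppose $(H,\tilde H)$ preserves $I$ and has $k$-jet $(\Lambda,\bar\Lambda)$. By the reality of $I$, the pair $(\overline{\tilde H},\bar H)$ also preserves $I$, and its first member has jet $\Lambda$. Hence $\tilde H=\bar H$. Thus
$$j^k\widehat{\operatorname{Aut}}(M,0)=\{\Lambda:(\Lambda,\bar\Lambda)\in\mathcal G_k\},$$
which is real algebraic. ∎

### §4.2. Proof of Theorem 2.1.4

*Step 1. Choice of $K$.* For a $\sigma$-solution, put $v(t)=t^{-c}u(t,0)$, with $u$ and $c$ as in Proposition 3.3.2. Take $j=1$ and $s=0$ in (3.3.3), and separate the part of $\phi_1$ that is linear in $v$. This gives
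$$\theta v-A(t)v=t^{-c}\big(q(t,v)+t^{K-c}\psi(t,\lambda,v)\big).\tag{4.2.1}$$
Here $q$ and $\psi$ are holomorphic, $q=O(|v|^2)$, and the meromorphic matrix $A$ is independent of $K$ and $\sigma$.

Let $b,\varepsilon_0$ be given by Proposition 3.4.2, and put $a=b+c+1$. Fix $K$ so large that Proposition 3.3.2 applies and
$$K-c\ge2a,\qquad K-r-c>a.$$
Then $\operatorname{ord}_0v>a$.

*Step 2. Removal of the Taylor polynomial.* Let $\Pi,\tilde\Pi$ be polynomial mappings of degree less than $K$, and let $\lambda$ be the list of coefficients of $\Pi-\mathrm{id}$ and $\tilde\Pi-\mathrm{id}$. Near $(Z,\zeta,\lambda)=0$, the equation $\rho(\Pi(Z),\tilde\Pi(\zeta))=0$ is equivalent to $\tau=\Xi(\chi,Z,\lambda)$, with $\Xi$ holomorphic. Let $\sigma$ be the sum of the terms of $\bar Q-\Xi$ of degree at least $K$ in $(\chi,Z)$. This single perturbation is used for the rest of the proof.

Let $H$ send $M$ into $M$ and have Taylor polynomial $\Pi$ close to the identity. Take $\tilde\Pi=\bar\Pi$. We can write $H=\Pi\circ(\mathrm{id}+h)$ with $h=O(|Z|^K)$. The function $\tau-\Xi$ vanishes at $(Z+h(Z),\zeta+\bar h(\zeta))$ for $(Z,\zeta)\in\mathcal M$ near $0$.

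For this value of $\lambda$, it follows that $\bar Q-\Xi=O(|x|^K)$, so $\tau-\Xi=\rho+\sigma$. Thus $(h,\bar h)$ is a $\sigma$-solution. It suffices to extend and bound such $h$ uniformly for small $\lambda$.

*Step 3. Extension along a line.* Choose $C\ge1$ and $0<\varepsilon_1\le\min(\varepsilon_0,1/(4C))$ so that the following holds near the set $|t|,|\lambda|,|v|\le\varepsilon_1$. The functions $q,\psi$ are holomorphic, $|q|\le C|v|^2$, $|\psi|\le C$, and $A$ has no pole other than $0$.

Let $R$ be the supremum of the $\varepsilon\le\varepsilon_1$ such that $v$ extends holomorphically to $|t|<\varepsilon$ with $|v(t)|\le|t|^a$. Since $v$ converges and $\operatorname{ord}_0v>a$, we have $R>0$. For $\varepsilon<R$, Proposition 3.4.2 and (4.2.1) give
$$\|v\|_\varepsilon\le\varepsilon^{-b-c}\cdot2C\varepsilon^{2a}=2C\varepsilon^{a+1}\le\tfrac12\varepsilon^a.\tag{4.2.2}$$

Suppose $R<\varepsilon_1$. Over $R/2\le|t|<R$, the graph of $v$ stays in a compact set near which (4.2.1) is a nonsingular holomorphic equation. By Cauchy's existence theorem, $v$ extends across every point of $|t|=R$, hence to a larger disc. By (4.2.2), the bound $|v|\le|t|^a$ persists on a slightly larger disc. This contradicts the definition of $R$. So $R=\varepsilon_1$.

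*Step 4. Extension to a ball.* Put $V(t,\xi)=t^{-c}u(t,t^c\xi)$, where $\xi=(\xi_2,\dots,\xi_m)$. Equation (3.3.3) with $s=t^{c-1}\xi$ gives
$$\partial_{\xi_j}V=F_j(t,\xi,\lambda,V),\qquad V(t,0)=v(t),$$
where the $F_j$ are fixed holomorphic germs. The function $\mu\mapsto V(t,\mu\xi)$ solves
$$\frac{dV}{d\mu}=\sum_j\xi_jF_j(t,\mu\xi,\lambda,V).$$
Therefore $V(t,\xi)=\Theta(t,\xi,\lambda,v(t))$, where the time-one map $\Theta$ of this equation is a fixed holomorphic germ vanishing at $0$.

By Step 3, there is $\varepsilon_2\in(0,1)$ such that, for all solutions with $\lambda$ small, $V$ extends holomorphically to $|t|,|\xi_j|\le\varepsilon_2$ and is bounded by $1$. The same then holds for $h(t,t^c\xi)$, with $h$ regarded as a function of $x$.

The substitution $x=(t,t^c\xi)$ sends distinct monomials $x^\alpha$ to distinct monomials of degree at most $(c+1)|\alpha|$. By the Cauchy estimates, the Taylor coefficients of $h$ satisfy
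$$|h_\alpha|\le\varepsilon_2^{-(c+1)|\alpha|}.$$
So $h$, and with it $H=\Pi\circ(\mathrm{id}+h)$, extends to a fixed ball with a fixed bound. ∎

### §4.3. Proofs of Theorems 2.1.3 and 1

*Proof of Theorem 2.1.3.* The map $j^k$ is continuous, and it is injective by Theorem 2.1.2. Suppose that $H_i\in\operatorname{Aut}(M,0)$ and that $j^kH_i$ converges in $G^k$. By Theorem 2.1.2, $j^lH_i$ converges in $G^l$ for every $l$.

For a fixed large $i_0$, Theorem 2.1.4 then applies to all $H_{i_0}^{-1}\circ H_i$ with $i\ge i_0$. These mappings are uniformly bounded on $\Omega$ and their Taylor coefficients converge. Hence $H_i$ converges uniformly near $0$ to an element of $\operatorname{Aut}(M,0)$.

It follows that $E=j^k\operatorname{Aut}(M,0)$ is closed and that $j^k$ is a homeomorphism onto $E$. By the closed subgroup theorem, $E$ is a real Lie subgroup of $G^k$. Let $\mathfrak e$ be its Lie algebra.

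An element of $\mathfrak e$ defines a continuous one-parameter group $H_\mu$ in $\operatorname{Aut}(M,0)$. Its jets of all orders have a common formal generator $X$, and $\partial_\mu H_\mu=(\partial_ZH_\mu)X$. We show that $X$ converges by the classical averaging argument. For small $\varepsilon>0$, the mapping $F=\int_0^\varepsilon H_\mu\,d\mu$ is holomorphic on $\Omega$ by Theorem 2.1.4, and $\partial_ZF(0)$ is invertible. Hence
$$X=(\partial_ZF)^{-1}(H_\varepsilon-\mathrm{id})$$
converges. Moreover $(X,\bar X)$ solves (2.1.1).

Suppose two such generators satisfy $j^kX=ij^kX'$. The pair $(X-iX',\ \bar X-i\bar X')$ solves (2.1.1), so it vanishes by admissibility. This forces $X=X'=0$. Thus $\mathfrak e\cap i\mathfrak e=0$, and $E$ is totally real.

Let $X_1,\dots,X_e$ correspond to a basis of $\mathfrak e$. The time-one map $\exp(\sum a_jX_j)(Z)$ is holomorphic in $(Z,a)$ near $0\in\mathbb C^N\times\mathbb C^e$. Its $k$-jet, as a function of $a$, is a holomorphic immersion at $0$. So it has a holomorphic local left inverse $a(\Lambda)$. Small real $a$ give automorphisms whose jets fill a neighborhood of the identity in $E$. If $\Lambda_0=j^kH^0$, then
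$$\Phi(\cdot,\Lambda)=H^0\circ\exp\Big(\sum_ja_j(\Lambda_0^{-1}\circ\Lambda)X_j\Big)$$
satisfies (iii). ∎

*Proof of Theorem 1.* We may assume $\hat{\mathcal F}\ne\emptyset$. Choose $H^0$ and $\iota$ as in Lemma 1.3, both convergent if $\mathcal F\neq\emptyset$. Let $k$ be admissible for $M'$, and let $\Psi'$ be the series given for $M'$ by Theorem 2.1.2. By Lemma 1.3, (i) holds with
$$\Psi(Z,\Lambda)=\Psi'\big(H^0(Z),\Lambda\circ j^k\iota\big),\qquad P(\Lambda)=\det(\Lambda\circ j^k\iota)_1.$$

The map $\Lambda'\mapsto\Lambda'\circ j^kH^0$ is complex linear and injective. It sends the invertible jets onto the intersection of its range with $J^k_*$. Hence (ii) and (iii) follow from Theorem 2.1.3. ∎

## §5. Dependence on the base point

**Theorem 5.1.** *If $M$ is real-analytic, one integer is admissible for $(M,p)$ for all $p\in M$ near $0$.*

The proof uses the classical principle that the exponents of an integrable family of differential equations are constant. We prove the version needed.

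*Proof.* The relations (3.2.2) are derived from (2.1.1) using finitely many meromorphic coefficients. So they hold for formal solutions at every point $q\in\mathcal M$ near $0$. The list $u$ consists of derivatives of $h$ of order at most $r$, and it determines $h$ and $g$. It thus suffices to bound, uniformly in $q$, the order of a nonzero formal power series solution at $q$ of $\partial_{x_j}u=A_ju$. We may assume $\nu\ge1$.

Let $\delta$ be a common denominator of the $A_j$. Choose the first coordinate vector $e_1$ so that $\delta(q+te_1)\not\equiv0$ for all $q$ near $0$, and put $u_q(t)=u(q+te_1)$. Each derivative of $u$, multiplied by a power of $\delta$, is a holomorphic matrix times $u$. Hence $u\ne0$ implies $u_q\ne0$. Moreover
$$\theta u_q=Au_q,\qquad A=tA_1(q+te_1).$$

Let $S$ be an irreducible germ of a complex analytic set at $0$. We shall bound $\operatorname{ord}u_q$ for $q\in S$ outside a proper analytic subgerm. Induction on $\dim S$ then proves the theorem.

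Let $\mathbb F$ be the field of meromorphic germs on $S$. Expansion of $f(q+te_1)$ in $t$, with $q\in S$, defines a homomorphism $f\mapsto f^\sharp$ from $\mathbb C\{x\}[1/\delta]$ to $\mathbb F((t))$.

*Step 1. A scalar equation.* By the cyclic vector lemma [PS, Proposition 2.9], there is a row vector $c_0$ over $\mathbb F((t))$ such that $c_0,\dots,c_{\nu-1}$ are independent, where $c_{j+1}=\theta c_j+c_jA$. After truncating and clearing denominators, we may take $c_0$ polynomial in $t$ and holomorphic in $q$.

Cramer's rule, followed by multiplication by a power of $\delta(q+te_1)$, gives
$$\sum_{j=0}^\nu a_j(q,t)c_j=0,$$
with $a_j$ holomorphic and $a_\nu\not\equiv0$ on $S\times\mathbb C$. Write, on $S$,
$$\sum_ja_j(q,t)\mu^j=t^e\big(\beta(q,\mu)+O(t)\big),\qquad0\ne\beta\in\mathbb F[\mu].$$

Suppose $q\in S$ and $a_\nu(q,\cdot)\not\equiv0$. The series $v=c_0u_q$ satisfies $\theta^jv=c_ju_q$. It is therefore nonzero and solves $\sum a_j\theta^jv=0$. Consequently
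$$\operatorname{ord}u_q\le\operatorname{ord}v,\qquad\beta(q,\operatorname{ord}v)=0.$$
It remains to show that $\beta$, divided by its leading coefficient, lies in $\mathbb C[\mu]$.

*Step 2. The roots are constant.* Let $D=\sum d_j\partial_{x_j}$, $d_j\in\mathbb F$, be a meromorphic vector field tangent to $S$. It acts on $\mathbb F$, on the algebraic closure $\bar{\mathbb F}$, and coefficientwise on $\bar{\mathbb F}((t))$. We have $D(f^\sharp)=\sum d_j(\partial_{x_j}f)^\sharp$. By the commutation in Proposition 3.2.1, the operator $\nabla=D-\sum d_jA_j^\sharp$ commutes with $\theta-A$.

Suppose a root $\mu\in\bar{\mathbb F}$ of $\beta$ has $D\mu\ne0$. After adding an integer to $\mu$, we may assume that no $\mu+j$, $j\ge1$, is a root. The Frobenius recursion then gives a nonzero $v\in\bar{\mathbb F}[[t]]$ with $\sum a_j(\theta+\mu)^jv=0$. The equations $c_jy_0=(\theta+\mu)^jv$, for $j<\nu$, define a nonzero $y_0\in\bar{\mathbb F}((t))^\nu$. It satisfies $Ty_0=0$, where $T=\theta+\mu-A$.

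The operator $T'=-(D\mu)^{-1}\nabla$ satisfies $[T,T']=1$. So the vectors $y_j=(T')^jy_0/j!$ satisfy $Ty_j=y_{j-1}$. Take the first linear relation
$$y_i=\sum_{j<i}f_jy_j,\qquad f_j\in\bar{\mathbb F}((t)).$$
Applying $T$ and comparing coefficients of $y_{i-1}$ gives $\theta f_{i-1}=1$. This is impossible for a Laurent series.

Thus every such $D$ annihilates the roots of $\beta$, hence the coefficients of the corresponding monic polynomial. These fields span the tangent space of $S$ at a generic point, so the coefficients are constants. ∎

*Proofs of Theorem 2 and Corollary 3.* Any integer larger than an admissible one is admissible. Theorem 2 therefore follows from Theorem 5.1, compactness and §4.3.

A real-analytic hypersurface in $\mathbb C^N$, $N\geq2$, that is nowhere of finite type is Levi flat, hence holomorphically degenerate. So Theorem 2 gives the sufficiency in Corollary 3. If $M$ is holomorphically degenerate, no $j^k_p$ is injective on $\operatorname{Aut}(M,p)$ [BER1, Theorem 2.2.1]. ∎

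## §6. Remarks on global automorphisms

Global automorphism groups of manifolds that are everywhere of finite type were studied in [BRWZ], [LMZ] and [DJL]. For compact manifolds, finite type at one point suffices.

**Theorem 6.1.** *Let $M$ be a compact, connected, real-analytic generic submanifold of a complex manifold. Suppose $M$ is holomorphically nondegenerate and of finite type at some point. Then its group of real-analytic CR automorphisms, with the $C^\infty$ topology, is a Lie group.*

*Proof.* Such an automorphism $f$ extends holomorphically near each point. Since $M$ is generic, the jets of the extension depend continuously on $f$.

Apply Theorem 2.1.4 in a chart at each $p\in M$, obtaining $W_p$ and $\Omega_p$. Shrink them so that $M\cap\Omega_p$ is connected and all the extensions take values in a compact part of the chart. If the jet of $f$ lies in $W_p$, its extension to $\Omega_p$ agrees with $f$ on $M\cap\Omega_p$, by the identity theorem.

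Cover $M$ by finitely many $\Omega_{p_i}$. The automorphisms $f$ for which the jets of $f$ and $f^{-1}$ lie in $W_{p_i}$ for every $i$ form a neighborhood of the identity. By Montel's theorem, this neighborhood is relatively compact in the group. A locally compact group acting continuously and effectively by smooth diffeomorphisms on a connected manifold is a Lie group [BM]. ∎
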